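\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\UHP}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\en}{\mathcal D}
\newcommand{\res}{\mathcal R}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[David circles and SLE]{David circles, conformal welding, and the Schramm--Loewner evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{David homeomorphism, exponentially integrable distortion, conformal welding, earthquake, grafting, Schramm--Loewner evolution}
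\subjclass[2020]{Primary 30C62, 60J67; Secondary 30C85, 30F60.}

\begin{abstract}
We prove that the Schramm--Loewner evolution $\SLE_\kappa$ is the image of a straight ray under a homeomorphism of exponentially integrable distortion, or David homeomorphism, if and only if $\kappa<4$. For $\kappa=4$, no subarc of the curve is the David image of a segment. The positive result comes from a deterministic welding theorem. We attach to a circle homeomorphism a capacity of arcs. If the homeomorphism is bi-H\"older and arcs of length $r$ have capacity $O(1/\log(1/r))$, then it is the welding homeomorphism of a David circle. Conversely, the bound $O(1/\log\log(1/r))$ holds for the welding homeomorphism of every David circle. The sufficient condition can hold when neither the homeomorphism nor its inverse has a David extension to the disk. The proof uses earthquakes and grafting to divide the distortion between the two sides of the curve.
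\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to give a new method for showing that a Jordan curve can be straightened by a homeomorphism of exponentially integrable distortion, and to decide exactly when this is possible for the Schramm--Loewner evolution. Such homeomorphisms are a standard replacement for quasiconformal maps in Complex Dynamics, where they create cusps; see \cite{LMMN}. We will see that they also produce the conformally invariant random curves of statistical physics, up to, but not including, the last parameter for which these curves are simple.

Let $F$ be an orientation-preserving homeomorphism of class $W^{1,1}_{\mathrm{loc}}$ on an open set $U\subset\widehat\C$. Its \textit{distortion} $K_F$ is the least function $K\geq 1$ with $\|DF\|^2\leq KJ_F$. We call $F$ a \textit{David homeomorphism} if
\[
\int_U e^{pK_F}\,d\sigma<\infty
\]
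for some $p>0$, where $\sigma$ is the spherical measure. David \cite{David} proved that every Beltrami coefficient $\mu$ on $\widehat\C$ for which $(1+|\mu|)/(1-|\mu|)$ has this integrability is the coefficient of a David homeomorphism of $\widehat\C$; see also \cite[Chapter 20]{AIM}. A \textit{David circle} is the image of $S^1$ under a David homeomorphism of $\widehat\C$. A \textit{David arc} is the image of $[0,1]$ under a David homeomorphism defined in a neighborhood of $[0,1]$.

Chordal $\SLE_\kappa$ is the random curve from $0$ to $\infty$ in the upper half-plane $\UHP$ whose Loewner driving function is $\sqrt\kappa$ times a Brownian motion. It is simple precisely when $\kappa\leq4$ \cite{RS}. Its closed counterpart, \textit{two-sided whole-plane} $\SLE_\kappa$, is a random loop through $0$ and $\infty$; we recall the definition in Section \ref{section:subcritical}.

\begin{theorem}\label{theorem:sle}
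Let $0<\kappa<4$. Almost surely, two-sided whole-plane $\SLE_\kappa$ is a David circle, and chordal $\SLE_\kappa$ is the image of the positive imaginary axis under a David homeomorphism of $\UHP$ onto itself.
\end{theorem}

\begin{theorem}\label{theorem:sle4}
Almost surely, no subarc of chordal $\SLE_4$ is a David arc.
\end{theorem}

For $\kappa<4$, Rohde and Schramm \cite{RS} proved that $\SLE_\kappa$ bounds H\"older domains, so it is conformally removable by the theorem of Jones and Smirnov \cite{JS}. David circles are removable as well \cite{LMMN}, and Theorem \ref{theorem:sle} explains the removability of $\SLE_\kappa$ by the uniqueness in David's theorem. Kavvadias, Miller, and Schoug showed that $\SLE_4$ fails the quasihyperbolic condition of Jones and Smirnov \cite{KMS1}, but is nevertheless removable \cite{KMS2}. They also found that its Riemann maps have modulus of continuity $(\log(1/r))^{-1/3+o(1)}$. A logarithmic modulus of continuity is permitted for David circles, so Theorem \ref{theorem:sle4} rests on a different obstruction.

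Random curves were constructed from the Beltrami equation by Astala, Jones, Kupiainen, and Saksman \cite{AJKS}. They applied the Beurling--Ahlfors extension to a random circle homeomorphism, noted that the resulting distortion lies outside the exponentially integrable class, and used the more general existence theorem of Lehto \cite{Lehto} instead. Theorem \ref{theorem:sle} shows that the David class does suffice for $\SLE_\kappa$, $\kappa<4$, once the curve is suitably parametrized.

We now turn to the deterministic theorem behind these results. Let $f$ and $g$ be conformal maps from the unit disk $\D$ and from its exterior onto the two sides of a Jordan curve. Then $h=g^{-1}\circ f\colon S^1\to S^1$ is a \textit{welding homeomorphism} of the curve. By the theorem of Beurling and Ahlfors \cite{BA}, the welding homeomorphisms of quasicircles are the quasisymmetric maps. Karafyllia and Ntalampekos \cite{KN} asked for a characterization of the welding homeomorphisms of David circles.

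The usual way to show that $h$ is such a homeomorphism is to extend $h$ or $h^{-1}$ to a David homeomorphism of $\D$. Sufficient conditions for an extension were found by J.~Chen, Z.~Chen, and He \cite{CCH}, by Zakeri \cite{Zakeri}, and in \cite{KN}, where the condition is the exponential integrability of the symmetric distortion; see also \cite{KO}. Geometric conditions on the curve were given by Guo, Koskela, and Takkinen \cite{GKT}. An extension of $h$ places all the distortion on one side of the curve. Our criterion uses both sides.

A continuous function $u$ from $S^1$ onto $[0,1]$ is \textit{unimodal} if $\{u\geq s\}$ is an arc for each $s\in(0,1)$. Its Douglas energy is
\[
\en(u)=\int_{S^1}\int_{S^1}\frac{|u(x)-u(y)|^2}{|x-y|^2}\,|dx||dy|.
\]
This is $2\pi$ times the Dirichlet integral of the harmonic extension of $u$. It is M\"obius invariant, and we use the same notation for functions on $\R$. For an orientation-preserving homeomorphism $h$ of $S^1$ and an arc $I$ of length $|I|<1$ we define
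\[
\capa_h(I)=\inf_u\left(\en(u)+\en(u\circ h^{-1})\right),
\]
where $u$ ranges over the unimodal functions that equal $1$ on $I$ and vanish outside an arc of length $1$. We call $h$ \textit{bi-H\"older} if $h$ and $h^{-1}$ are H\"older continuous.

\begin{theorem}\label{theorem:main}
Let $h\colon S^1\to S^1$ be an orientation-preserving homeomorphism.
\begin{enumerate}[\upshape(i)]
\item If $h$ is bi-H\"older and
\begin{equation}\label{eq:sufficient}
\capa_h(I)=O\left(\frac1{\log(1/|I|)}\right)\quad\text{as }|I|\to0,
\end{equation}
then $h$ is a welding homeomorphism of a David circle.
\item If $h$ is a welding homeomorphism of a David circle, then
\begin{equation}\label{eq:necessary}
\capa_h(I)=O\left(\frac1{\log\log(1/|I|)}\right)\quad\text{as }|I|\to0.
\end{equation}
\end{enumerate}
\end{theorem}

The rates differ by one logarithm, so the theorem is not the full characterization requested in \cite{KN}. They are close enough, however, to locate the threshold for $\SLE$: Theorem \ref{theorem:sle} follows from (i), and Theorem \ref{theorem:sle4} from a version of (ii) for slits. In Remark \ref{remark:examples} we show that the rate in (ii) is attained, and that (i) applies to a homeomorphism $h$ such that neither $h$ nor $h^{-1}$ has a David extension. Bi-H\"older continuity alone does not even imply that a welding curve exists, by an example of Oikawa \cite{Oikawa}. Dirichlet integrals with matching boundary values appear in the welding criterion of Hamilton \cite{Hamilton}. Unimodality reflects the fact that a David circle is surrounded at each point by many loops that cross it only twice.

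To prove (i), we approximate $h$ by earthquakes, using the finite version of Thurston's earthquake theorem due to Gardiner, Hu, and Lakic \cite{GHL}. If a flat strip is grafted into each fault line, with width equal to the amount of shear, then the earthquake becomes quasiconformal with a universal constant. This idea comes from McMullen's complex earthquakes \cite{McMullen}. The grafted surface supplies the parametrization of the curve. We show that the strips can be removed with distortion $O(n)$ at hyperbolic distance $n$ from the origin, and that \eqref{eq:sufficient} prevents grafting from shrinking this distance by more than a constant factor. A different analogy between earthquakes and David's theorem was studied by Hu and Su \cite{HS}.

We close the introduction with two questions.

\begin{question}
Can the welding homeomorphisms of David circles be characterized by the analogous capacities of pairs of nested arcs?
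\end{question}

\begin{question}
Can the homeomorphisms in Theorem \ref{theorem:sle} be chosen so that $e^{pK_F}$ is integrable for every $p>0$?
\end{question}

We prove Theorem \ref{theorem:main} in Section \ref{section:main}, and Theorems \ref{theorem:sle} and \ref{theorem:sle4} in Section \ref{section:consequences}. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Proof of the main theorem}\label{section:main}

In Section \ref{section:earthquakes} we establish four lemmas on finite earthquakes. The two parts of the theorem are proved in Sections \ref{section:sufficient} and \ref{section:necessary}.

\subsection{Earthquakes and grafting}\label{section:earthquakes}

In $\D$ we use the hyperbolic metric $d$ of curvature $-1$, with balls $B(z,r)$. Distances on $S^1$ are Euclidean, and $[a,b]$ is the counterclockwise arc from $a$ to $b$. Let $x_1,x_2,y_1,y_2\in S^1$ be in counterclockwise order. For $A=[x_2,y_1]$ and $A'=[y_2,x_1]$ we have the M\"obius invariant quantity
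\begin{equation}\label{eq:liouville}
\Lambda(A,A')=\int_A\int_{A'}\frac{|dx||dy|}{|x-y|^2}
=\log\frac{|x_1-y_1||x_2-y_2|}{|x_1-x_2||y_1-y_2|}=2\log\coth\frac d2,
\end{equation}
where $d$ is the distance between the geodesics that span $A$ and $A'$.

A \textit{finite lamination} is a finite collection of disjoint complete geodesics $\ell\subset\D$, called \textit{leaves}, with weights $m_\ell>0$. The components of the complement are the \textit{gaps}. A \textit{left earthquake} $E$ along the lamination assigns an automorphism $E_G$ of $\D$ to each gap $G$, subject to the following rule. If $G$ and $G'$ are adjacent along $\ell$, then $E_G^{-1}\circ E_{G'}$ is the translation of length $m_\ell$ along $\ell$ that moves the arc of $S^1$ on the side of $G'$ counterclockwise. The maps $E_G$ induce a homeomorphism of $S^1$, also denoted by $E$.

The finite earthquake theorem \cite{GHL} states that every map from a finite set $X\subset S^1$ to $S^1$ that preserves the cyclic order is the restriction of a left earthquake whose leaves join non-adjacent points of $X$. The inverse of a left earthquake is a right earthquake along the image leaves, with the same weights. By reflection, the lemmas below hold for right earthquakes too.

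Our first lemma is a variant of the estimates of earthquake measures by cross-ratios in \cite{GHL}.

\begin{lemma}\label{lemma:shear}
Let $A,A'$ be disjoint closed arcs and $0<\delta<1$. Let $m$ be the total weight of the leaves that join $A$ to $A'$ and whose endpoints have distance at least $\delta$ from the four endpoints of $A$ and $A'$. Then, for an absolute constant $C$,
\[
m\leq\Lambda(E(A),E(A'))+3\log(1/\delta)+C.
\]
\end{lemma}

\begin{proof}
Suppose that an earthquake is the identity on a gap, and that $[e,f]$ is the arc behind one of the leaves bounding that gap. Then the earthquake maps each $x\in[e,f]$ into $[x,f]$, because $x$ is moved by successive translations, each acting counterclockwise within a subarc of $[e,f]$.

We use the notation of \eqref{eq:liouville}. The leaves in the statement can be listed as $\ell_1,\dots,\ell_r$, with endpoints $e_i,f_i$ in the counterclockwise order
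\[
e_1\leq\dots\leq e_r<x_1<x_2<f_r\leq\dots\leq f_1<y_1<y_2.
\]
No other leaf separates two of them. Normalize $E$ to be the identity on the gap adjacent to $\ell_1$ on the side of $y_1,y_2$. Then $E(x_j)\in[x_1,f_1]$ and $E(y_j)\in[y_1,e_1]$, so $|E(x_j)-E(y_j)|\geq\delta$ for $j=1,2$.

On the gap adjacent to $\ell_r$ on the side of $x_1,x_2$, the earthquake equals $T=T_1\circ\dots\circ T_r$, where $T_i$ is the translation from $e_i$ to $f_i$ of length $m_{\ell_i}$. The first paragraph, applied to $T^{-1}\circ E$, gives $E(x_j)\in T([x_1,f_r])$.

Pass to the real line by the Cayley transform that sends $e_r$ to $\infty$. In this coordinate $[x_1,f_r]$ has length at most $C/\delta$. The map $T_i$ sends $(-\infty,f_i]$ into itself, so its pole lies to the right of $f_i$ or at $\infty$. Hence $T_i'\leq T_i'(f_i)=e^{-m_{\ell_i}}$ on $(-\infty,f_i]$, and $T'\leq e^{-m}$ on $(-\infty,f_r]$. Returning to the circle, we get $|E(x_1)-E(x_2)|\leq Ce^{-m}/\delta$. The claim follows from \eqref{eq:liouville}.
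\end{proof}

Let $m(z)$ be the total weight of the leaves that meet $B(z,1)$.

\begin{lemma}\label{lemma:mass}
If $|E(x)-E(y)|\geq c|x-y|^a$ on $S^1$, then $m(z)\leq C\log\frac e{1-|z|}$ in $\D$, where $C$ depends only on $a$ and $c$.
\end{lemma}

\begin{proof}
Let $\varphi$ be an automorphism of $\D$ with $\varphi(0)=z$, and consider the earthquake $E\circ\varphi$. The endpoints of a leaf meeting $B(0,1)$ are a definite distance apart. Divide $S^1$ into a fixed large number of equal arcs, and group these leaves by the pair of arcs that they join. Apply Lemma \ref{lemma:shear} to each group, with $A,A'$ the concentric arcs of double length. Since $|\varphi'|\geq(1-|z|)/2$, formula \eqref{eq:liouville} bounds the weight of each group by $C\log\frac e{1-|z|}$.
\end{proof}

The \textit{grafted surface} $S$ is obtained by cutting $\D$ along each leaf $\ell$ and inserting the flat strip $\ell\times[0,m_\ell]$. It carries a complete metric $d_S$ and the associated conformal structure. Collapsing the strips gives a proper $1$-Lipschitz map $\pi\colon S\to\D$ of degree one. We call the sets $\ell\times\{y\}$ \textit{lines}. Each line separates $S$. We measure the \textit{width} of a set of lines by $dy$, so the lines that meet a path have total width at most the length of the path.

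Balls of radius $2$ in $S$ have area bounded by an absolute constant. Indeed, the part of such a ball in the gaps projects isometrically into a ball $B(z,2)$. As in the last proof, the leaves meeting $B(z,2)$ fall into boundedly many groups, each linearly ordered by separation. In each group the lines meeting the ball have total width at most $4$, and each line meets the ball in a set of length at most $4$.

The next lemma removes the strips at a cost that depends only on their local weight. It is in the spirit of the theorem of Sullivan, Epstein, and Marden \cite{EM}.

\begin{lemma}\label{lemma:ungraft}
Let $\omega\colon\D\to[1,\infty)$ be a bounded function such that $\log\omega$ is $1$-Lipschitz and $m(z)\leq\omega(z)$. Then there is a quasiconformal homeomorphism $P\colon S\to\D$ with
\[
d(P,\pi)\leq1\quad\text{and}\quad K_P\leq C\,\omega\circ\pi,
\]
where $C$ is an absolute constant.
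\end{lemma}

\begin{proof}
Let $d_\ell$ be a signed distance to the leaf $\ell$. Let $b_\ell\colon S\to\R$ equal $\pm m_\ell/2$ where $\pm d_\ell\circ\pi>0$, and be linear, with slope $1$, across the strip of $\ell$. Fix a smooth $\chi\colon\R\to[0,1]$ supported in $(-1,1)$ with $\chi(0)=1$. For $p\in S$ and $z=\pi(p)$ we define
\[
V(p)=\frac1{\omega(z)}\sum_\ell b_\ell(p)\chi(d_\ell(z))\nabla d_\ell(z)
\quad\text{and}\quad P(p)=\exp_z(\eps V(p)),
\]
where $\eps\in(0,1)$ is a small absolute constant. Only leaves meeting $B(z,1)$ contribute, so $|V|\leq1$ and $d(P,\pi)\leq1$. The map $P$ is locally Lipschitz.

All functions $b_\ell$ are constant on each gap and on each line. Hence, in a gap or along a line, the covariant derivative of $V$ is bounded by an absolute constant. Across the strip of $\ell$ the point $z$ is constant, and the derivative of $V$ is $\nabla d_\ell(z)/\omega(z)$. We identify the tangent planes at $z$ and $P(p)$ by parallel transport. Then $DP=\mathrm{Id}+O(\eps)$ a.e.\ in the gaps. In a strip, the columns of $DP$ are
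\[
e_1+O(\eps)\quad\text{and}\quad\frac{\eps}{\omega(z)}(e_2+O(\eps)),
\]
where $e_1$ is the unit tangent of $\ell$ and $e_2=\nabla d_\ell$. For small $\eps$ we obtain $J_P>0$ and $K_P\leq C\omega\circ\pi$ a.e.

Thus $P$ is quasiregular, and in particular open and discrete with positive local degrees. Letting $\eps$ decrease to $0$ gives a proper homotopy from $P$ to $\pi$. So $P$ is proper of degree one, and hence a homeomorphism.
\end{proof}

The following lemma is the key estimate. It controls the conformal geometry of $S$ by the two Douglas energies. For a unimodal function $u$ and $0<s<1$, we put $I_s=\{u\geq s\}$, we let $O_s$ be the closure of $S^1\setminus I_s$, and we let $g_s$ be the geodesic that spans $I_s$. The arcs $I_{s'}$ and $O_s$ are disjoint for $s<s'$, and Fubini's theorem gives
\begin{equation}\label{eq:layers}
\en(u\circ E^{-1})=4\iint_{s<s'}\Lambda(E(I_{s'}),E(O_s))\,ds\,ds'.
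\end{equation}
Here $E$ may be replaced by any circle homeomorphism, including the identity.

\begin{lemma}\label{lemma:modulus}
Let $u$ be unimodal. The family of curves in $S$ that have length at least $1$ and meet $\pi^{-1}(g_s)$ for all $s\in(0,1)$ has modulus at most
\[
C\left(\en(u)+\en(u\circ E^{-1})\right),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We disregard the finitely many $s$ for which $g_s$ is a leaf. Then $\gamma_s=\pi^{-1}(g_s)$ is a curve that crosses the strips perpendicularly. Let $N_s$ be its closed $1$-neighborhood in $S$. Every curve of the family has length at least $1$ in each $N_s$, so $\varrho=\int_0^1\mathbf 1_{N_s}\,ds$ is admissible. Moreover,
\[
\int_S\varrho^2=2\iint_{s<s'}\operatorname{Area}(N_s\cap N_{s'})\,ds\,ds'.
\]
Fix $s<s'$ and write $\Lambda=\Lambda(I_{s'},O_s)$ and $\Lambda^*=\Lambda(E(I_{s'}),E(O_s))$. By \eqref{eq:layers}, it suffices to prove that
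\begin{equation}\label{eq:area}
\operatorname{Area}(N_s\cap N_{s'})\leq C(\Lambda+\Lambda^*).
\end{equation}

We may assume that $N_s\cap N_{s'}\neq\emptyset$. Then $d_0=d(g_s,g_{s'})\leq2$, and \eqref{eq:liouville} gives $\Lambda\geq c$ and $d_0\geq e^{-C\Lambda}$. Normalize so that $0$ is the midpoint of the common perpendicular of $g_s$ and $g_{s'}$. Consider the segments
\[
Z=\{z\in g_s:d(z,g_{s'})\leq2\}\quad\text{and}\quad Z'=\{z\in g_{s'}:d(z,g_s)\leq2\}.
\]
If $z\in g_s$ has distance $t$ from the foot of the perpendicular, then $\sinh d(z,g_{s'})=\sinh d_0\cosh t$. Hence $Z\cup Z'\subset B(0,C\Lambda)$.

Suppose that a leaf meets $Z$ at $z$, with angle $\alpha$, and meets $Z'$ at $z'$. Then
\[
\sin\alpha=\frac{\sinh d(z',g_s)}{\sinh d(z,z')}\geq e^{-C\Lambda}.
\]
The same bound holds for the angle at $z'$. Moving the viewpoint from $z$ or $z'$ to $0$ changes visual angles by a factor of at most $e^{C\Lambda}$. So the leaf joins $I_{s'}$ to $O_s$, and its endpoints have distance at least $e^{-C\Lambda}$ from the endpoints of these arcs. By Lemma \ref{lemma:shear}, the leaves that meet both $Z$ and $Z'$ have total weight
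\begin{equation}\label{eq:common}
m\leq\Lambda^*+C\Lambda.
\end{equation}

Let $q_1,q_2$ be the first and last points of $\gamma_s$ within distance $2$ of $\gamma_{s'}$. Join $q_i$ to a point $q_i'\in\gamma_{s'}$ by a path of length at most $2$. The subarc $\beta\subset\gamma_s$ from $q_1$ to $q_2$ projects into $Z$, and the subarc $\beta'\subset\gamma_{s'}$ from $q_1'$ to $q_2'$ projects into $Z'$. A line that crosses $\beta$ separates $q_1$ from $q_2$, so it meets $\beta'$ or one of the two short paths. These lines therefore have total width at most $m+4$. By \eqref{eq:common},
\[
\operatorname{length}(\beta)\leq\operatorname{length}(Z)+m+4\leq C(\Lambda+\Lambda^*).
\]
The set $N_s\cap N_{s'}$ lies within distance $1$ of $\beta$, so it is covered by $C(\Lambda+\Lambda^*)$ balls of radius $2$. This proves \eqref{eq:area}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main} (i)}\label{section:sufficient}

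Constants in this subsection may depend on $h$. We divide the proof into four steps.

\medskip
\noindent\textit{Step 1: Approximation by earthquakes.} Let $j$ be a multiple of $3$, and let $E_j$ be the earthquake given by the finite earthquake theorem that agrees with $h$ at the $j$-th roots of unity. Then $E_j\to h$ uniformly. We claim that
\begin{equation}\label{eq:holder}
c|x-y|^a\leq|E_j(x)-E_j(y)|\leq C|x-y|^{1/a},
\end{equation}
with constants independent of $j$. For $|x-y|\geq30/j$ this follows from monotonicity and the same property of $h$. Next, each gap has three roots of unity on its boundary. Their mutual distances, and those of their images, are at least $cj^{-C}$. So the M\"obius map of each gap, and hence $E_j$, is $Cj^C$-bi-Lipschitz on $S^1$. For $|x-y|<30/j$ we obtain
\[
cj^{-C}|x-y|\leq|E_j(x)-E_j(y)|\leq C\min\{j^{-c},\,j^C|x-y|\},
\]
which gives \eqref{eq:holder} with a larger $a$.

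Let $u$ be unimodal, equal to $1$ on an arc and to $0$ on another, with $\en(u)<\infty$. By \eqref{eq:liouville} and \eqref{eq:holder},
\[
\Lambda(E_j(I_{s'}),E_j(O_s))\leq C\Lambda(I_{s'},O_s)+C(u).
\]
Hence \eqref{eq:layers} and dominated convergence give
\begin{equation}\label{eq:convergence}
\en(u\circ E_j^{-1})\to\en(u\circ h^{-1}).
\end{equation}

\medskip
\noindent\textit{Step 2: Factorization of the earthquakes.} Let $S_j^+$ and $S_j^-$ be the surfaces grafted along the laminations of $E_j$ and $E_j^{-1}$. The earthquake maps the gaps of $S_j^+$ isometrically onto those of $S_j^-$. On the two sides of a strip of width $m_\ell$ these isometries differ by a translation of length $m_\ell$, so they extend over the strip as an affine shear of slope $1$. We obtain a $3$-quasiconformal homeomorphism $\Sigma_j\colon S_j^+\to S_j^-$.

By \eqref{eq:holder} and Lemma \ref{lemma:mass}, we may apply Lemma \ref{lemma:ungraft} to both surfaces, with $\omega(z)$ the minimum of $C\log\frac e{1-|z|}$ and $1+\sum_\ell m_\ell$. This gives quasiconformal maps $P_j^\pm\colon S_j^\pm\to\D$. In particular, there is a conformal map $w_j^+$ of $S_j^+$ onto $\D$. Put
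\[
w_j^-=w_j^+\circ\Sigma_j^{-1}\quad\text{and}\quad Q_j^\pm=w_j^\pm\circ(P_j^\pm)^{-1}.
\]
The maps $Q_j^\pm$ are quasiconformal, so they extend to homeomorphisms of $\overline\D$. They satisfy
\begin{equation}\label{eq:factor}
K_{Q_j^\pm}(z)\leq C\log\frac e{1-|z|}\ \text{ in }\D
\qquad\text{and}\qquad Q_j^+=Q_j^-\circ E_j\ \text{ on }S^1.
\end{equation}
The last identity holds because $P_j^\pm$ lie within bounded distance of the collapsing maps, and $\Sigma_j=E_j$ on the gaps. We choose $w_j^+$ so that $Q_j^+$ fixes the cube roots of unity.

\medskip
\noindent\textit{Step 3: A H\"older estimate at the boundary.} For $\xi\in S^1$ let $N=N(\xi,r)=\{z\in\D:|z-\xi|<r\}$. We will show that for all small $r$, uniformly in $\xi$,
\begin{equation}\label{eq:boundary}
\limsup_{j\to\infty}\diam Q_j^\pm(N)\leq4r^c,
\end{equation}
where the diameter is Euclidean.

Let $I$ be the arc of length $100r$ centered at $\xi$. Then $N$ lies behind the geodesic spanning $I$, at hyperbolic distance more than $1$ from it. By \eqref{eq:sufficient} there is a competitor $u$ for $\capa_h(I)$ with $\en(u)+\en(u\circ h^{-1})\leq C/\log(1/r)$. It vanishes on one of the three closed arcs $A$ between the cube roots of unity.

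Take a curve in $\D$ from $Q_j^+(N)$ to $A=Q_j^+(A)$. Its preimage under $w_j^+$ has infinite length. The projection of this preimage by $\pi$ starts behind the geodesic spanning $I$ and converges to a point of $A$, so it meets every $g_s$. By Lemma \ref{lemma:modulus} and \eqref{eq:convergence}, the curves from $Q_j^+(N)$ to $A$ have modulus at most $C/\log(1/r)$ for large $j$. On the other hand, $Q_j^+(N)$ is connected and $|A|=2\pi/3$. So the standard lower bound for the modulus in a disk shows that this modulus is at least $c/\log(4/\diam Q_j^+(N))$. This proves \eqref{eq:boundary} for $Q_j^+$.

For $Q_j^-$, take instead a competitor $u$ for $\capa_h(h^{-1}(2I))$. It obeys the same energy bound, since $h^{-1}$ is H\"older continuous, and it vanishes on one of the arcs $A$. For large $j$ the function $u\circ E_j^{-1}$ equals $1$ on $I$. It vanishes on $E_j(A)$, and $Q_j^-(E_j(A))=A$. We apply Lemma \ref{lemma:modulus} to the earthquake $E_j^{-1}$ and this function. Since $w_j^-$ is $3$-quasiconformal, the same argument gives \eqref{eq:boundary}.

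\medskip
\noindent\textit{Step 4: Passage to the limit.} The maps $Q_j^\pm$ are equicontinuous at the points of $\D$ by \eqref{eq:factor}, and at the points of $S^1$ by \eqref{eq:boundary}. Along a subsequence they converge uniformly to maps $Q^\pm$ of $\overline\D$ onto itself that send $S^1$ onto $S^1$. The limits are not constant, so they are locally quasiconformal homeomorphisms of $\D$ onto $\D$. They satisfy the distortion bound in \eqref{eq:factor}, and $Q^+=Q^-\circ h$ on $S^1$.

By \eqref{eq:boundary} we have $1-|Q^\pm(z)|\leq C(1-|z|)^c$. Hence $H^\pm=(Q^\pm|_\D)^{-1}$ satisfy
\[
K_{H^\pm}(w)\leq C\log\frac e{1-|H^\pm(w)|}\leq C\log\frac e{1-|w|}.
\]
The right-hand side is exponentially integrable. Let $\iota(z)=1/\bar z$. By David's theorem there is a David homeomorphism $F$ of $\widehat\C$ with the Beltrami coefficient of $H^+$ in $\D$ and that of $\iota\circ H^-\circ\iota$ outside $\overline\D$. The maps
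\[
f=F\circ Q^+\quad\text{and}\quad g=F\circ\iota\circ Q^-\circ\iota
\]
are conformal maps onto the two sides of $F(S^1)$. They are continuous up to $S^1$, where $f=g\circ h$. This completes the proof.\qed

\subsection{Proof of Theorem \ref{theorem:main} (ii)}\label{section:necessary}

We need some length-area estimates, which go back to \cite{Lehto,David}. We state them in a form that also applies to $\SLE_4$. The inverse of a David homeomorphism $\Psi$ lies in $W^{1,2}_{\mathrm{loc}}$ and has finite distortion \cite{HK}. Thus, for Borel functions $\varrho\geq0$, a change of variables gives
\begin{equation}\label{eq:inverse}
\int(\varrho\circ\Psi^{-1})^2\|D\Psi^{-1}\|^2\leq\int\varrho^2K_\Psi.
\end{equation}

\begin{lemma}\label{lemma:david}
Let $\D^+=\D\cap\UHP$, and let $\Psi\colon\overline{\D^+}\to\overline\UHP$ be a topological embedding with $\Psi^{-1}(\R)=[-1,1]$ and $\Psi(0)=0$. Suppose that $|\Psi|\geq r_0>0$ on the unit semicircle, and that $\Psi$ is a David homeomorphism in $\D^+$ with $\int_{\D^+}e^{pK_\Psi}\leq M$. Then the following hold, with constants depending only on $p$ and $M$.
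\begin{enumerate}[\upshape(a)]
\item For $k\geq1$ and $A_k=\{z\in\D^+:e^{-k}<|z|<e^{1-k}\}$ we have $\int_{A_k}K_\Psi\leq Cke^{-2k}$.
\item $|\Psi(\zeta)|\geq r_0\exp(-C\log^2(e/|\zeta|))$ for $\zeta\neq0$.
\item For $0<\rho<1/e$, the images of the semicircles $|z|=t$, $\rho<t<1$, have modulus at least $c\log\log(1/\rho)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Jensen's inequality.

For (b), consider the semicircles $|w|=r$, where $|\Psi(\zeta)|<r<r_0$. The preimage of each one joins the negative axis to the positive axis and separates $\zeta$ from the unit semicircle. So it contains a point of modulus at least $|\zeta|$, and it has length at least $1$ for the density $\varrho(z)=|z|^{-1}\mathbf 1_{\{|z|>|\zeta|/e\}}$. By \eqref{eq:inverse} and (a),
\[
\frac1\pi\log\frac{r_0}{|\Psi(\zeta)|}\leq\int_{\D^+}\varrho^2K_\Psi\leq C\log^2\frac e{|\zeta|}.
\]

For (c), let $\varrho$ be admissible for the image curves. For a.e.\ $t\in(\rho,1)$ the Cauchy--Schwarz inequality gives $1\leq\int_{|z|=t}(\varrho\circ\Psi)^2J_\Psi\cdot\int_{|z|=t}K_\Psi$. Hence
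\[
\int\varrho^2\geq\int_\rho^1\Big(\int_{|z|=t}K_\Psi\Big)^{-1}dt.
\]
By (a) and the Cauchy--Schwarz inequality, the interval $(e^{-k},e^{1-k})$ contributes at least $c/k$.
\end{proof}

Now let $h=g^{-1}\circ f$ be a welding homeomorphism of $F(S^1)$, where $F$ is a David homeomorphism. We may assume that $F(\D)=f(\D)$. Then $H^+=f^{-1}\circ F$ and $H^-=\iota\circ g^{-1}\circ F\circ\iota$ are homeomorphisms of $\overline\D$ that are David in $\D$, and $H^-=h\circ H^+$ on $S^1$.

Let $I$ be a short arc, let $\xi$ be an endpoint of $(H^+)^{-1}(I)$, and let $\rho$ be the diameter of the latter arc. After M\"obius changes of coordinates, Lemma \ref{lemma:david} applies to $H^\pm$ at $\xi$, with constants independent of $\xi$. Part (b) gives
\begin{equation}\label{eq:depth}
\log(1/|I|)\leq C\log^2(1/\rho).
\end{equation}
Fix a small $\rho_0>0$, depending only on $H^+$. Let $U(z)$ be continuous, equal to $1$ for $|z-\xi|\leq\rho$, equal to $0$ for $|z-\xi|\geq\rho_0$, and an affine function of $\log\log(1/|z-\xi|)$ in between. By (a),
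\[
\int_\D|\nabla U|^2K_{H^\pm}\leq\frac C{(\log\log(1/\rho))^2}\sum_{k\leq C\log(1/\rho)}\frac1k\leq\frac C{\log\log(1/\rho)}.
\]
The function $u=U\circ(H^+)^{-1}|_{S^1}$ is a competitor for $\capa_h(I)$, and $u\circ h^{-1}=U\circ(H^-)^{-1}|_{S^1}$. The Dirichlet principle, \eqref{eq:inverse}, and \eqref{eq:depth} now give \eqref{eq:necessary}.\qed

\begin{remark}\label{remark:examples}
We describe two homeomorphisms in a real coordinate near one point. Away from that point they are taken to be bi-Lipschitz.

The map $h(x)=\operatorname{sgn}(x)/\log(1/|x|)$ extends as a radial stretching with distortion $\log(1/|z|)$, so it is a welding homeomorphism of a David circle. For $I=[-r,r]$ we have $\capa_h(I)\geq c/\log(1/|h(I)|)\geq c/\log\log(1/r)$. Thus the rate in \eqref{eq:necessary} is attained.

Next, let $G=\bigcup_{j\geq0}[4^j,2\cdot4^j]$. Put $h(x)=x$ for $x\leq0$, and
\[
h(e^{-t})=\exp\left(-t-\tfrac12\dist(t,G)\right).
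\]
This map is bi-H\"older, and it satisfies \eqref{eq:sufficient}. Indeed, if $\dist(I,0)\geq|I|^{1/2}$, then up to a similarity $h$ is uniformly bi-Lipschitz on the concentric interval of length $|I|^{1/2}$. Otherwise $I\subset[-e^{-n},e^{-n}]$ with $n$ comparable to $\log(1/|I|)$. Then the function $x\mapsto|G\cap[0,\min\{n,\log(1/|x|)\}]|$ is invariant under $h$, has energy $O(n)$, and takes its maximum, which is at least $cn$, on $I$.

However, neither $h$ nor $h^{-1}$ has a David extension. Let $s=4^j$. The semicircles $|w|=e^{-t}$, $13s/4<t<7s/2$, have modulus $s/(4\pi)$. Looking at their endpoints, we see that their preimages under an extension of $h$ cross $\{3s<\log(1/|z|)<13s/4\}$, and that their preimages under an extension of $h^{-1}$ cross $\{7s/2<\log(1/|z|)<29s/8\}$. For a David extension, \eqref{eq:inverse} and Lemma \ref{lemma:david} (a) would bound this modulus independently of $s$.
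\end{remark}

\section{Consequences for the Schramm--Loewner evolution}\label{section:consequences}

In this section we verify the sufficient condition for $\kappa<4$, and we show that the slit version of the necessary condition fails for $\kappa=4$.

\subsection{The case $\kappa<4$}\label{section:subcritical}

Let $\gamma=\sqrt\kappa\in(0,2)$. Two-sided whole-plane $\SLE_\kappa$ is the Jordan curve $\Gamma=\eta_1\cup\eta_2$, where $\eta_1$ is a whole-plane $\SLE_\kappa(2)$ from $0$ to $\infty$ and, given $\eta_1$, the curve $\eta_2$ is a chordal $\SLE_\kappa$ from $0$ to $\infty$ in $\C\setminus\eta_1$. The law of $\Gamma$ is invariant under $z\mapsto1/z$, by the reversibility of these two processes \cite{MS,Zhan}.

Let $\nu$ be the boundary measure on $\R$ of a quantum wedge of weight $2$, in the circle average embedding. Let $\phi$ be the increasing homeomorphism of $\R$ with $\phi(0)=0$ and $d\phi=\nu$. We use only the following known facts.

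\begin{enumerate}[label=(W\arabic*)]
\item\label{w1} There are conformal maps $f_\pm$ from the upper and lower half-planes onto the two sides of $\Gamma$, fixing $0$ and $\infty$, such that $f_-^{-1}\circ f_+=\phi_-^{-1}\circ\phi_+$ on $\R$, where $\phi_\pm$ are independent copies of $\phi$. See \cite[Theorem 1.8]{Sheffield} and \cite[Theorems 1.2 and 1.5]{DMS}.

\item\label{w2} For fixed $q\in\R$, the function $x\mapsto\phi(\phi^{-1}(q)+\lambda x)-q$ has the law of $\phi$, for a suitable random $\lambda>0$. See \cite[Proposition 1.7]{Sheffield}.

\item\label{w3} By the definition of the wedge, in the coordinates $x=\pm e^{-t}$, $t\geq0$, we have $\nu=\exp(\frac\gamma2(B_{2t}-bt))\,\nu^\dagger$. Here $b=2/\gamma-\gamma/2>0$, the process $B$ is a Brownian motion, and $\nu^\dagger$ is the Gaussian multiplicative chaos of the field
\[
\frac\gamma2\sum_{k\geq1}(\pm1)^k\sqrt{2/k}\;Y_k(t).
\]
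The $Y_k$ are stationary Ornstein--Uhlenbeck processes with covariance $e^{-k|t-t'|}$, independent of each other and of $B$.

\item\label{w4} The mass of a non-degenerate compact interval in $[-1,1]\setminus\{0\}$ has finite moments of all orders in $(-\infty,4/\gamma^2)$, and $\phi$ is almost surely locally bi-H\"older. These are standard properties of subcritical chaos; see \cite{RV} and \cite[Section 3]{AJKS}. The second one extends to the origin by \ref{w2}.
\end{enumerate}

We need an estimate near the origin that survives a union bound over $e^n$ points. The exponent $4/\gamma^2>1$ in \ref{w4} provides this.

\begin{lemma}\label{lemma:peak}
There are $\eps,C>0$ such that for each integer $n\geq1$ the following holds with probability at least $1-Ce^{-(1+\eps)n}$. There is an even continuous function $U\colon\R\to[0,1]$, non-increasing on $[0,\infty)$, with $U(e^{-n})=1$, $U(e^{-\eps n})=0$, and
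\[
\en(U\circ\phi_+)+\en(U\circ\phi_-)\leq C/n.
\]
\end{lemma}

\begin{proof}
Fix $\theta\in(1,4/\gamma^2)$ and $\eps\in(0,1/2)$ with $\theta(1-2\eps)\geq1+3\eps$. In the first two steps we work with one copy of $\phi$.

For $k\in\mathbb Z$ let $C_k=\{x\in\R:e^{-k-1}\leq|x|\leq e^{-k}\}$. Let $m_k=\nu(C_k)$, and let $\mu_k$ be the smaller of the masses of the two components of $C_k$. Put
\[
T_k=\sum_{i\geq k}m_i,\qquad T_k'=\sum_{i\geq k}\mu_{i+1},\qquad J_k=[-\log T_k,-\log T_k'].
\]
Then $-\log|\phi(x)|\in J_k$ for $x\in C_k$. By \ref{w3} and \ref{w4}, for small $a\in(0,1)$ and $k\geq0$ we have $\E m_k^a\leq Ce^{-ck}$, and hence $\E T_k^a\leq Ce^{-ck}$. Also, $\mu_1$ has all negative moments. We may therefore fix an integer $A$ such that, with $N=An$, the event
\begin{equation}\label{eq:typical}
\mu_1\geq e^{-\eps n}\quad\text{and}\quad T_N\leq e^{-n}/4
\end{equation}
has probability at least $1-Ce^{-2n}$.

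\medskip
\noindent\textit{Step 1: The bad scales.} Let $M,M'$ be large constants, to be chosen in Step 2. We call an index $i\geq0$ \textit{heavy} if $m_i>e^M\mu_{i+1}$. We call it \textit{rough} if
\[
\frac1{\mu_{i+2}^2}\iint\frac{|\phi(x)-\phi(y)|^2}{|x-y|^2}\,dx\,dy>M',
\]
where the integral is over the pairs $x,y\in C_i\cup C_{i+1}$ of the same sign. This integral is almost surely finite, by the H\"older bound $|\phi(x)-\phi(y)|^2\leq C|x-y|^c\,\nu([x,y])$ for $x<y$ and Fubini's theorem.

Let $\mathcal B$ be the union of the intervals $J_k$, $k\geq0$, with $|J_k|>M+2$, and of the sets $J_i\cup J_{i+1}$ with $i$ rough. For a finite set of indices $\beta$ we define
\begin{align*}
X_\beta={}&\Big|\bigcup_{i\in\beta\text{ heavy}}[-\log m_i,-\log\mu_{i+1}]\Big|\\
&+2\,\#\{i\in\beta\text{ heavy}\}+2(M+2)\,\#\{i\in\beta\text{ rough}\}.
\end{align*}
We write $X=X_{[0,N)}$. We claim that on the event \eqref{eq:typical},
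\begin{equation}\label{eq:bad}
|\mathcal B\cap[0,n]|\leq X.
\end{equation}

On this event, $J_k$ misses $[0,n]$ for $k\geq N$. Suppose that $s\in J_k\cap[0,n]$ and $|J_k|>M+2$. The indices that are not heavy contribute at most $e^MT_k'\leq T_k/4$ to the sum $T_k$. The indices $i\geq N$ contribute at most $e^{-s}/4\leq T_k/4$. So the heavy indices $i\in[k,N)$ satisfy $\sum m_i\geq T_k/2\geq e^{-s}/2$, and each of them has $\mu_{i+1}\leq T_k'\leq e^{-s}$. Consequently, either $s\in[-\log m_i,-\log\mu_{i+1}]$ for one of them, or
\[
\sum_{i<N\text{ heavy}}2m_ie^s\,\mathbf 1_{\{m_ie^s<1\}}\geq1.
\]
Each term of this sum has integral $2$ over $s\in\R$. Thus the first two terms of $X$ bound the measure of the set of such $s$. The remaining intervals in $\mathcal B$ have length at most $M+2$, and they are accounted for by the third term. This proves \eqref{eq:bad}.

\medskip
\noindent\textit{Step 2: An exponential moment.} We will choose $M$ and $M'$, independently of $n$, so that
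\begin{equation}\label{eq:moment}
\E e^{\theta X}\leq e^{\eps n}.
\end{equation}

Let $D,R$ be large integers. For $a\in\{0,\dots,R\}$, delete from $[0,N)$ the indices $i$ with $\lfloor i/D\rfloor\equiv a\pmod{R+1}$. What remains is a collection $\mathcal P_a$ of blocks of at most $RD$ consecutive indices, separated by $D$ deleted indices. Each index survives for $R$ values of $a$. Hence $X\leq R^{-1}\sum_a\sum_{\beta\in\mathcal P_a}X_\beta$, and by convexity
\begin{equation}\label{eq:shifts}
\E e^{\theta X}\leq\max_a\E\prod_{\beta\in\mathcal P_a}e^{\theta(1+1/R)X_\beta}.
\end{equation}

The variable $X_\beta$ does not change when $\nu$ is multiplied by a constant. By \ref{w3}, for $\beta=[i,i')$ it is a function of the processes $Y_k(t)$ and the increments of $B_{2t}$ in the window $i\leq t\leq i'+2$, and its law is invariant under translation of $\beta$. Let $\mathcal H_\beta$ be the Gaussian space spanned by these variables. By the Markov property of the $Y_k$, elements of two such spaces whose windows have distance $t$ have correlation at most $e^{-t}$ in absolute value. So for $\xi_\beta\in\mathcal H_\beta$, $\beta\in\mathcal P_a$, we have
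\[
\Var\sum_\beta\xi_\beta\leq p\sum_\beta\Var\xi_\beta,\qquad\text{where}\quad p=1+2\sum_{k\geq1}e^{-(D-2)k}.
\]
Under this condition, the inequality of Chen, Dafnis, and Paouris \cite[Theorem 1]{CDP} states that $\E\prod F_\beta\leq\prod(\E F_\beta^p)^{1/p}$ for non-negative $F_\beta$ measurable with respect to $\mathcal H_\beta$. (It is stated for finite-dimensional spaces, and extends by martingale convergence.) Since $X_\beta$ increases with $\beta$, we deduce from \eqref{eq:shifts} that
\[
\E e^{\theta X}\leq\left(\E e^{\theta'X_{[0,RD)}}\right)^N,\qquad\text{where}\quad\theta'=\theta(1+1/R)p.
\]
Fix $D$ and $R$ so that $\theta'<4/\gamma^2$. The first term of $X_{[0,RD)}$ is at most
\[
Z=\log\Big(\max_{0\leq i\leq RD}m_i\Big/\min_{0\leq i\leq RD}\mu_i\Big),
\]
and $\E e^{\theta'Z}<\infty$ by \ref{w4} and H\"older's inequality. By dominated convergence, $\E e^{\theta'X_{[0,RD)}}\to1$ if we first let $M'\to\infty$ and then $M\to\infty$. We choose $M,M'$ so that this expectation is at most $e^{\eps/A}$. This gives \eqref{eq:moment}.

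\medskip
\noindent\textit{Step 3: Construction of $U$.} Let $\mathcal B_\pm$ and $X_\pm$ correspond to $\phi_\pm$. By independence and \eqref{eq:moment},
\[
\mathbb P\big(X_++X_->(1-2\eps)n\big)\leq e^{-\theta(1-2\eps)n+2\eps n}\leq e^{-(1+\eps)n}.
\]
Suppose that this event does not occur, and that \eqref{eq:typical} holds for both copies. By \eqref{eq:bad}, the set $G=[\eps n,n]\setminus(\mathcal B_+\cup\mathcal B_-)$ has measure at least $\eps n$. Put
\[
V(q)=|\{s\in G:|q|\leq e^{-s}\}|\quad\text{and}\quad U=V/|G|.
\]
It remains to show that $v=V\circ\phi$ satisfies $\en(v)\leq Cn$ for $\phi=\phi_\pm$.

The oscillation $o_k$ of $v$ on $C_k$ is at most $|G\cap J_k|$. By \eqref{eq:typical} it vanishes unless $0<k<N$, and by the definition of $\mathcal B$ it is at most $M+2$. For $k\geq j+2$ we have $\iint_{C_j\times C_k}|x-y|^{-2}\leq Ce^{j-k}$. So these pairs of sets contribute at most
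\[
C\sum_{k\geq j+2}e^{j-k}(o_j+\dots+o_k)^2\leq C\sum_ko_k^2\leq CN.
\]
The remaining pairs $x,y$ lie in a set $C_i\cup C_{i+1}$, and only $0\leq i<N$ matters. Those of opposite signs contribute at most $C$ for each $i$. If $i$ is rough, then $v$ is constant on $C_i\cup C_{i+1}$. Otherwise we use that $V$ is a $1$-Lipschitz function of $\log|q|$, which gives $|v(x)-v(y)|\leq|\phi(x)-\phi(y)|/\mu_{i+2}$. So the pairs of the same sign contribute at most $M'$. Altogether $\en(v)\leq CN\leq Cn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:sle}]
Let $h=\phi_-^{-1}\circ\phi_+$ be as in \ref{w1}. It is locally bi-H\"older by \ref{w4}. By \ref{w2} and the affine invariance of $\en$, Lemma \ref{lemma:peak} also holds with $U$ centered at any fixed point $q$. By the Borel--Cantelli lemma, almost surely, for each bounded interval and all large $n$, its conclusion holds at every point $q\in e^{-n}\mathbb Z$ of that interval.

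Let $I$ be a short interval in a fixed compact set, and let $n$ be the largest integer with $|\phi_+(I)|\leq e^{-n}$. Then $n\geq c\log(1/|I|)$, and $\phi_+(I)\subset[q-e^{-n},q+e^{-n}]$ for some $q\in e^{-n}\mathbb Z$. Let $U$ be the function centered at $q$, and put $u=U\circ\phi_+$. Then $u$ is unimodal and equals $1$ on $I$, and the diameter of its support tends to $0$ uniformly with $|I|$. Since $u\circ h^{-1}=U\circ\phi_-$, we have
\[
\en(u)+\en(u\circ h^{-1})\leq C/\log(1/|I|).
\]

Thus, after conjugation by a Cayley transform, the hypotheses of Theorem \ref{theorem:main} (i) hold near every point other than $\infty$. The local properties just proved are unchanged if $h$ is inverted or composed with linear maps, so they are properties of $\Gamma$. By the invariance of the law of $\Gamma$ under $z\mapsto1/z$, they hold near $\infty$ as well. By compactness and Theorem \ref{theorem:main} (i), $h$ is a welding homeomorphism of a David circle. David circles are conformally removable \cite{LMMN}, so any two curves with this welding homeomorphism differ by a M\"obius map. Hence $\Gamma$ is a David circle.

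For the chordal statement, precompose with a M\"obius map to obtain a David homeomorphism $F$ of $\widehat\C$ that maps $[0,\infty]$ onto $\eta_1$ and $[-\infty,0]$ onto $\eta_2$. Let $\psi\colon\C\setminus\eta_1\to\UHP$ be a conformal map, determined by $\eta_1$, that fixes $0$ and $\infty$. Then $\psi(\eta_2)$ is a chordal $\SLE_\kappa$, and it is the image of the positive imaginary axis under the homeomorphism $z\mapsto\psi(F(z^2))$ of $\UHP$. The distortion $K_F(z^2)$ of this map is exponentially integrable by H\"older's inequality.
\end{proof}

\subsection{The case $\kappa=4$}

Let $\eta$ be a chordal $\SLE_4$, with Loewner maps $g_t$ and driving function $W_t=2B_t$; we refer to \cite{Lawler} for the basic facts. Put $f_t=g_t-W_t$. For $0\leq s<t$, let $y_s(t)<0<x_s(t)$ be the two images of $\eta(s)$ under $f_t$. Both $x_s(t)$ and $|y_s(t)|$ are strictly decreasing in $s$. As functions of $t$, the points $x_s$ and $y_s$ start from $0$ and solve
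\[
dx=\frac2x\,dt-dW_t.
\]
In particular, for a stopping time $s$, the process $x_s/2$ is a two-dimensional Bessel process, determined by the increments of $W$ after time $s$.

Let $\res(t,r)$ be the modulus of the family of crosscuts of $\UHP$ that lie in $\{|w|\geq r\}$ and join $y_s(t)$ to $x_s(t)$ for some $s<t$. They correspond to loops around the tip that meet $\eta[0,t]$ once. The function $\res(t,r)$ is non-increasing in $r$ and vanishes for large $r$.

Consider the curves in $\UHP$ that join the negative axis to the positive axis and meet $\{r\leq|w|\leq r'\}$. The density $1/|w|$ on $\{r/e<|w|<er'\}$ is admissible for them, so they have modulus at most $\pi(2+\log(r'/r))$. It follows that $\res$ is finite and that
\begin{equation}\label{eq:scale}
\res(t,r)\leq\res(t,r')+\pi(2+\log(r'/r))\qquad\text{for }r<r'.
\end{equation}

\begin{lemma}\label{lemma:slit}
Let $0<a<a'<b'<b$. If $\eta[a,b]$ is a David arc, then there are $c,C>0$ such that $\res(t,r)\geq c\log\log(1/r)-C$ for all $t\in[a',b']$ and $0<r<1/e$.
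\end{lemma}

\begin{proof}
Let $\eta[a,b]=F([0,1])$, where $F$ is a David homeomorphism and $F(0)=\eta(a)$. For $t\in[a',b']$ write $\eta(t)=F(\xi)$. There is $\rho_0>0$, independent of $t$, such that $F$ maps the disk $|z-\xi|\leq\rho_0$ into $\UHP\setminus\eta[0,a]$. The image meets $\eta[0,t]$ exactly in $F([\xi-\rho_0,\xi])$. Hence
\[
\Psi(z)=f_t(F(\xi-\rho_0z^2))
\]
extends to an embedding of $\overline{\D^+}$. It maps each semicircle centered at $0$ to a crosscut joining $y_s(t)$ to $x_s(t)$ for some $s$.

The hypotheses of Lemma \ref{lemma:david} hold with $p,M,r_0$ independent of $t$. For $p$ and $M$ this follows from H\"older's inequality. For $r_0$ it follows from the joint continuity of $f_t^{-1}(w)$ on $[0,b]\times\overline\UHP$. For small $r$, part (b) of that lemma shows that $|\Psi(z)|\geq r$ when $|z|\geq\rho=\exp(-c\sqrt{\log(1/r)})$. Part (c) now gives the claim.
\end{proof}

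The next lemma says that when the tip nearly touches the past of the curve, the many scales that this creates carry only a bounded amount of modulus.

\begin{lemma}\label{lemma:neck}
There is an absolute constant $C$ such that
\[
\res(t,x_s(t))\leq\res(s,\sqrt{t-s})+C\qquad\text{for all }0<s<t.
\]
\end{lemma}

\begin{proof}
Let $\ell=x_s(t)-y_s(t)$. Since $d\ell/dt=2/x_s+2/|y_s|\geq8/\ell$, we have $\ell\geq4\sqrt{t-s}$.

Take a crosscut in the family defining $\res(t,x_s(t))$, with endpoints $y_{s'}(t)$ and $x_{s'}(t)$. Then $x_{s'}(t)\geq x_s(t)$, so $s'\leq s$ and $|y_{s'}(t)|\geq|y_s(t)|$. Thus one endpoint has absolute value at least $\ell/2$. The crosscuts that meet $\{\ell/2\leq|w|\leq2\ell\}$ have modulus at most $C$. The others lie in $\{|w|>2\ell\}$ and have $s'<s$.

By reflection, $\psi=f_s\circ f_t^{-1}$ extends to a univalent function on $\{|w|>\ell\}$ that omits $0$ and satisfies $\psi(w)=w+O(1)$ at $\infty$. The growth theorem, applied to $1/\psi(1/z)$, gives $|\psi(w)|\geq|w|/4$ for $|w|\geq2\ell$. Hence $\psi$ maps the remaining crosscuts conformally into the family defining $\res(s,\ell/2)$, and $\res(s,\ell/2)\leq\res(s,\sqrt{t-s})$.
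\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:sle4}]
Fix $s_0>0$ and a large integer $L_0$. Put $L_{j+1}=L_j^{3/2}$ and $\delta_j=(\log L_j)^{-2}$. Let $\tau_0$ be the first time at which $x_{s_0}=e^{-L_0}$. We will show that, with probability at least $1-C/L_0$, there are times $s_0<\tau_0\leq s_1<\tau_1\leq\cdots$ such that for all $j\geq0$,
\begin{equation}\label{eq:chain}
\begin{gathered}
x_{s_j}(\tau_j)\leq e^{-L_j},\qquad\tau_{j+1}-\tau_j\leq L_j^3e^{-L_j},\\
\tau_{j+1}-s_{j+1}\geq\delta_j\,x_{s_j}(s_{j+1})^2.
\end{gathered}
\end{equation}

\medskip
\noindent\textit{Step 1: Construction of the times.} Suppose that $\tau_j$ is a stopping time, that $s_j$ is determined by the path up to $\tau_j$, and that $x_{s_j}(\tau_j)\leq e^{-L_j}$. We condition on the path up to $\tau_j$, and we write $x=x_{s_j}$, $L=L_j$, and $\delta=\delta_j$.

Let $t_0=\tau_j$, and let $t_{i+1}$ be the first time after $t_i$ at which $|\log x-\log x(t_i)|=1$. Put $\rho_i=x(t_i)$. By the strong Markov property and scaling, the rescaled paths
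\[
u\mapsto\rho_i^{-1}\big(W_{t_i+\rho_i^2u}-W_{t_i}\big),\qquad0\leq u\leq\rho_i^{-2}(t_{i+1}-t_i),
\]
are independent and identically distributed, and their durations have finite mean. Since $\kappa=4$, the process $\log x$ is a local martingale, so $\log\rho_i$ is a symmetric simple random walk.

We call step $i$ \textit{successful} if $x_{t_i}(t)\leq\rho_ie^{-L^{3/2}}$ for some $t\in[t_i+\delta\rho_i^2,t_{i+1}]$. This event depends only on the $i$-th rescaled path. To estimate its probability, rescale so that $t_i=0$, $W_0=0$, and $\rho_i=1$. A planar Brownian motion from $0$ visits the disk $|z|\leq r$ during $[1,2]$ with probability at least $c/\log(1/r)$ for small $r$ \cite{Spitzer}. By scaling, $x_{t_i}$ takes a value at most $e^{-L^{3/2}}$ during $[\delta,2\delta]$ with probability at least $cL^{-3/2}$. If also $|W|\leq1/4$ on $[0,2\delta]$, then $3/4\leq x\leq5/4+16\delta/3$ there, so the step has not yet ended. Hence a step is successful with probability at least
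\[
cL^{-3/2}-Ce^{-c/\delta}\geq cL^{-3/2},
\]
provided that $L_0$ is large.

Now consider the first $\lfloor L^{7/4}\rfloor$ steps.
\begin{itemize}
\item The probability that none is successful is at most $\exp(-cL^{1/4})$.
\item The probability that $\log\rho_i$ rises above $-L/2$ during these steps is at most $\exp(-cL^{1/4})$, by the maximal form of Hoeffding's inequality.
\item The probability that their rescaled durations add up to more than $L^3$ is at most $C/L$, by Markov's inequality.
\end{itemize}
Let $s_{j+1}=t_i$, where $i$ is the first successful step, and let $\tau_{j+1}$ be the first time $t$ that witnesses its success. Then $\tau_{j+1}$ is a stopping time, and the path up to $\tau_{j+1}$ determines $s_{j+1}$. With conditional probability at least $1-C/L$, these times satisfy the conditions in \eqref{eq:chain}. If they do, we continue. Since $\sum_j1/L_j\leq C/L_0$, this proves the claim.

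\medskip
\noindent\textit{Step 2: The modulus grows too slowly.} Assume \eqref{eq:chain}, and let $R_j=\res(s_j,\sqrt{\tau_j-s_j})$. By the last condition in \eqref{eq:chain}, by \eqref{eq:scale}, and by Lemma \ref{lemma:neck} together with $s_{j+1}\geq\tau_j$, we have
\[
R_{j+1}\leq\res(s_{j+1},x_{s_j}(s_{j+1}))+C\log(1/\delta_j)\leq R_j+C\log\log L_j.
\]
Since $\log L_j=(3/2)^j\log L_0$ and $R_0<\infty$, it follows that $R_j=O(j^2)$. Another application of Lemma \ref{lemma:neck} gives
\[
\res(\tau_j,e^{-L_j})\leq R_j+C=O(j^2)=o(\log L_j).
\]
By Lemma \ref{lemma:slit}, the arc $\eta[a,b]$ is not a David arc whenever $0<a<s_0$ and $\sup_j\tau_j<b$.

Finally, fix rationals $0<a<s_0<b$ and let $L_0\to\infty$. Then $\tau_0\to s_0$ and $\sum_jL_j^3e^{-L_j}\to0$. So the probability that \eqref{eq:chain} holds with $\sup_j\tau_j<b$ tends to $1$. Hence, almost surely, $\eta[a,b]$ is not a David arc for any rationals $0<a<b$. A subarc of a David arc is a David arc, and the theorem follows.
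\end{proof}

\end{document}
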